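\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newcommand{\zz}{\mathbb Z}
\newcommand{\rr}{\mathbb R}
\newcommand{\pp}{\mathbb P}
\newcommand{\ff}{\mathbb F}
\newcommand{\co}{\mathcal O}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\CH}{\op{CH}}
\newcommand{\ind}{\op{ind}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{On multiplicative forms and rational compositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A form $\varphi$ is {\it multiplicative} if $\varphi(X)\varphi(Y)=\varphi(Z)$ for some rational functions $Z$ of $X$ and $Y$. Pfister showed that the dimension of an anisotropic multiplicative quadratic form is a power of two. We extend this to every degree and every characteristic: if a multiplicative form has no non-trivial zeros over extensions of degree prime to $p$, then its dimension is a power of $p$. More generally, any {\it rational composition} $\alpha(X)\beta(Y)=\gamma(Z)$ of forms with this property satisfies the Hopf--Stiefel condition modulo $p$, and the resulting bound on dimensions is sharp. In degree two, this gives the Hopf--Stiefel inequality for arbitrary anisotropic quadratic forms.
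\end{abstract}

\maketitle

\section{Introduction}

The norms of complex numbers, quaternions and octonions express a product of two sums of $n$ squares as a sum of $n$ squares, for $n=2,4,8$. More generally, let $\alpha,\beta,\gamma$ be forms of the same degree $d$ over a field $k$, in $r$, $s$ and $n$ variables. A {\it composition} of these forms is an identity
\begin{equation}
\label{comp}
\alpha(X_1,\ldots,X_r)\cdot\beta(Y_1,\ldots,Y_s)=\gamma(Z_1,\ldots,Z_n).
\end{equation}
It is called {\it bilinear} if each $Z_i$ is bilinear in $X$ and $Y$, and {\it rational} if the $Z_i$ are arbitrary elements of $k(X,Y)$. The basic problem is to find how small $n$ can be. For a prime $p$, define the {\it Hopf--Stiefel function} by
$$
r\circ_p s:=\min\{n\ |\ (x+y)^n=0\ \text{in}\ \ff_p[x,y]/(x^r,y^s)\}.
$$

For bilinear compositions of real sums of squares, Hopf \cite{Hop} and Stiefel \cite{Sti} proved that $n\geq r\circ_2 s$ by topological methods. Behrend \cite{Beh} gave a proof by intersection theory, valid over real closed fields. Over an arbitrary field of characteristic different from two, a weaker inequality was obtained by Shapiro and Szyjewski \cite{SS} from the Chow ring of the complement of a quadric. The full inequality is due to Dugger and Isaksen \cite{DI}, who used motivic cohomology. All these arguments rely on the regularity of the map $Z$.

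Rational compositions are much more abundant. Pfister \cite{Pf1} proved that a product of a sum of $r$ squares and a sum of $s$ squares in a field is always a sum of $r\circ_2 s$ squares, and that over $\rr(X,Y)$ fewer squares do not suffice. His lower bound uses the special properties of sums of squares. The question whether it holds for all anisotropic quadratic forms goes back to Shapiro, see \cite[Chapter 14]{Sha}. Some anisotropy is necessary here, since a hyperbolic plane represents everything.

The most prominent case is $\alpha=\beta=\gamma$, where a form admitting a rational composition is called {\it multiplicative}. In characteristic different from two, the anisotropic multiplicative quadratic forms are exactly the Pfister forms \cite{Pf2}, so their dimension is a power of two. In higher degree, the forms with a bilinear composition were classified by Schafer \cite{Sch}, and the rational notion was studied by Pumpl\"un \cite{Pum}. The standard examples of prime degree $p$ are norms of field extensions, reduced norms of division algebras and, for $p=3$, norms of Albert algebras. Their dimensions are $p$, $p^2$ and $27$. Pfister's proof rests on the Cassels--Pfister subform theorem, which is not available in higher degree, and we know of no earlier result restricting the dimension of a general multiplicative form.

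We treat both problems at once. Call a form {\it $p$-anisotropic} if it has no non-trivial zero over any finite extension of $k$ of degree prime to $p$. The {\it index} of a form is the greatest common divisor of the degrees of the finite extensions over which it has such a zero. We prove:

\begin{theorem}
\label{Main-intro}
Let $k$ be any field and $p$ be a prime.
\begin{itemize}
\item[$(1)$] If $p$-anisotropic forms $\alpha,\beta,\gamma$ of dimensions $r,s,n$ admit a rational composition (\ref{comp}), then
$$
n\geq r\circ_p s.
$$
In fact, the field generated by the ratios of the non-zero $Z_i$ has transcendence degree at least $(r\circ_p s)-1$ over $k$.
\item[$(2)$] The dimension of a $p$-anisotropic multiplicative form is $p^a$ for some $a\geq 0$. If $a>0$, the index of the form is exactly $p$.
\item[$(3)$] For all $p,r,s$, the equality $n=r\circ_p s$ is attained by suitable $p$-anisotropic forms over a field of any prescribed characteristic.
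\end{itemize}
\end{theorem}

The forms may be singular, and the characteristic may divide their degree. By Springer's theorem, an anisotropic quadratic form is $2$-anisotropic. So we get:

\begin{corollary}
\label{quad}
If anisotropic quadratic forms of dimensions $r,s,n$ over any field admit a rational composition, then $n\geq r\circ_2 s$.
\end{corollary}

In higher degree, the absence of zeros over $k$ alone is not sufficient: anisotropic multiplicative forms exist in all dimensions (Example \ref{generic-norm}).

The difficulty with a rational composition is that the map to $\pp^{n-1}$ given by $Z$ can be undefined at rational points, so it need not give a morphism between the complements of the hypersurfaces defined by the forms. We pass to the normalised graph $W$ of this map. It carries two line bundles, the pull-backs of $\co(1,1)$ from $\pp^{r-1}\times\pp^{s-1}$ and of $\co(1)$ from $\pp^{n-1}$. Identity (\ref{comp}) shows that they are isomorphic away from a closed subset all of whose closed points have degree divisible by $p$. Hence their first Chern classes act in the same way on the {\it isotropic Chow groups} of $W$, in the sense of Vishik \cite{Iso}. We cannot compute these groups, but the degree map modulo $p$ is defined on them. This is enough to read off the binomial coefficients.

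The plan of the paper is the following. Section \ref{section-anis} collects the facts about anisotropic classes that we use. In Section \ref{section-repr} we find a numerical obstruction to representing a section of a line bundle by an anisotropic form. Section \ref{section-MT} contains the main theorem, for any number of factors, and the proof of part $(1)$. Part $(2)$ is proved in Section \ref{section-mult}, and part $(3)$ in Section \ref{section-sharp}.

\section{Anisotropic classes and isotropic Chow groups}
\label{section-anis}

The ground field $k$ is arbitrary, all schemes are of finite type over $k$, and a variety is an integral scheme. We fix an integer $N\geq 1$.

\begin{definition}
A scheme $T$ is {\it $N$-anisotropic} if $N$ divides the degree $[k(x):k]$ of every closed point $x\in T$.
\end{definition}

The empty scheme is $N$-anisotropic. So is any scheme admitting a morphism to an $N$-anisotropic one, since closed points map to closed points and degrees are multiplicative in towers. A finite union of $N$-anisotropic closed subsets is $N$-anisotropic as well.

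A {\it form} of degree $d\geq 1$ and {\it dimension} $n$ is a non-zero homogeneous polynomial $\varphi$ of degree $d$ in $n$ variables. We write $Q_\varphi\subset\pp^{n-1}$ for its scheme of zeros, and call $\varphi$ {\it $N$-anisotropic} if $Q_\varphi$ is. For $N=p$ this agrees with the notion used in the Introduction. For $n\geq 2$, the index $\ind(\varphi)$ is the largest $N$ for which $\varphi$ is $N$-anisotropic. Springer's theorem \cite[Corollary 18.5]{EKM} says that an anisotropic quadratic form stays anisotropic over every extension of odd degree. It holds in any characteristic.

The next definition is that of Vishik \cite{Iso}, applied to schemes which need not be smooth.

\begin{definition}
Let $W$ be a proper scheme. A class in $\CH_*(W)/N$ is {\it anisotropic} if it lies in the image of $h_*$ for some morphism $h:T\to W$, where $T$ is proper and $N$-anisotropic. The {\it isotropic Chow group} $\CH^{iso}_*(W)$ is the quotient of $\CH_*(W)/N$ by the anisotropic classes.
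\end{definition}

The anisotropic classes do form a subgroup, as one sees by taking disjoint unions. We need only the following elementary properties.

\begin{proposition}
\label{iso}
Let $W$ be a proper scheme.
\begin{itemize}
\item[$(1)$] The degree map descends to $\deg:\CH^{iso}_0(W)\to\zz/N$.
\item[$(2)$] For a line bundle $L$ on $W$, the operator $c_1(L)\cap-$ descends to $\CH^{iso}_*(W)$.
\item[$(3)$] Let $B\subset W$ be an $N$-anisotropic closed subset. If line bundles $L$ and $M$ are isomorphic on $W\setminus B$, then $c_1(L)$ and $c_1(M)$ act in the same way on $\CH^{iso}_*(W)$.
\end{itemize}
\end{proposition}

\begin{proof}
Push-forwards preserve the degree, which gives $(1)$. Part $(2)$ follows from the projection formula $c_1(L)\cap h_*(a)=h_*(c_1(h^*L)\cap a)$, see \cite[Proposition 2.5]{Ful}.

For $(3)$, let $a\in\CH_*(W)$. Chern classes commute with restriction to open subsets, so the class $c_1(L)\cap a-c_1(M)\cap a$ vanishes on $W\setminus B$. By the localisation sequence \cite[Proposition 1.8]{Ful}, it comes from $\CH_*(B)$. Thus it is anisotropic.
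\end{proof}

\section{Sections represented by an anisotropic form}
\label{section-repr}

Let $P$ be a projective variety with a line bundle $L$, and let $f$ be a non-zero section of $L^{\otimes d}$, with scheme of zeros $D\subset P$. Let $E/k(P)$ be a finite extension, and let $L_E$ be the fibre of $L$ at the corresponding $E$-point of $P$. Suppose that a form $\gamma$ of degree $d$ {\it represents} $f$ over $E$, that is,
$$
\gamma(z_1,\ldots,z_n)=f\quad\text{in}\ L_E^{\otimes d},\qquad\text{for some}\ z_1,\ldots,z_n\in L_E.
$$
The $z_i$ are not all zero, so they define an $E$-point $(z_1:\ldots:z_n)$ of $\pp^{n-1}$. Let $S\subset\pp^{n-1}$ be the closure of its image. The dimension of $S$ is the transcendence degree over $k$ of the field generated by the ratios of the non-zero $z_i$.

\begin{theorem}
\label{repr}
Suppose that $D$ and $S\cap Q_\gamma$ are $N$-anisotropic. Let $\dim S<e\leq\dim P$, and let $c$ be a homogeneous integral polynomial of degree $\dim P-e$ in the Chern classes of vector bundles on $P$. Then
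$$
[E:k(P)]\cdot\deg\big(c_1(L)^e\cdot c\cap[P]\big)\equiv 0\pmod N.
$$
\end{theorem}

\begin{proof}
Let $W$ be the normalisation in $E$ of the closure of the image of $\op{Spec}(E)\to P\times S$. This is a normal projective variety with function field $E$. It comes with morphisms
$$
P\stackrel{\pi}{\longleftarrow}W\stackrel{g}{\longrightarrow}S,
$$
and $\pi_*[W]=[E:k(P)]\cdot[P]$. Put $M=g^*\co(1)$, and let $w_1,\ldots,w_n\in H^0(W,M)$ be the pull-backs of the homogeneous coordinates.

At the generic point of $W$, the vectors $(z_i)$ and $(w_i)$ define the same point of $\pp^{n-1}$. So there is a non-zero rational section $\theta$ of $\pi^*L\otimes M^{-1}$ with $z_i=\theta\cdot w_i$ for all $i$. Since $\gamma$ is homogeneous of degree $d$,
\begin{equation}
\label{unit}
\pi^*f=\theta^d\cdot\gamma(w_1,\ldots,w_n).
\end{equation}

Consider the closed subset
$$
B=\pi^{-1}(D)\cup g^{-1}(S\cap Q_\gamma)\subset W.
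$$
Each of the two pieces maps to an $N$-anisotropic scheme, so $B$ is $N$-anisotropic. On $U=W\setminus B$, the regular sections $\pi^*f$ and $\gamma(w_1,\ldots,w_n)$ vanish nowhere. By (\ref{unit}), both $\theta^d$ and $\theta^{-d}$ are regular on $U$. As $U$ is normal, $\theta$ and $\theta^{-1}$ are regular on $U$ too. Hence $\theta$ gives an isomorphism $M|_U\cong\pi^*L|_U$.

Let $a=\pi^*c\cap[W]\in\CH_e(W)$. By Proposition \ref{iso},
$$
\deg\big(c_1(\pi^*L)^e\cap a\big)\equiv\deg\big(c_1(M)^e\cap a\big)\pmod N.
$$
We apply the projection formula \cite[Theorem 3.2]{Ful} to both sides. The left side is $[E:k(P)]\cdot\deg(c_1(L)^e\cdot c\cap[P])$. The right side is $\deg(c_1(\co(1))^e\cap g_*a)$. It is zero, since $g_*a$ belongs to $\CH_e(S)$ and $e>\dim S$.
\end{proof}

\begin{remark}
The exceptional divisors of $\pi$ need not be anisotropic, and their classes may be non-zero in $\CH^{iso}_*(W)$. The role of (\ref{unit}) is to show that $\theta$ has neither a zero nor a pole along such a divisor. Comparing characteristic numbers on the graph of a rational map modulo an index is also the pattern of Rost's degree formula, see \cite{Mer}. That formula is not needed here.
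\end{remark}

\begin{example}
Let $\op{char}(k)\neq 2$, and let $\alpha(X)=b(X,X)$ be an anisotropic quadratic form of dimension $r>2^m$, where $b$ is symmetric bilinear and $m\geq 1$. Suppose that an anisotropic quadratic form $\gamma$ represents the Gram determinant
$$
\alpha(X)\alpha(Y)-b(X,Y)^2
$$
over $k(X,Y)$. We claim that $\dim\gamma\geq 2^{m+1}-1$.

The field $k(X,Y)$ is the function field of $P=\op{Gr}(2,r)\times\pp^4$. Let $\mathcal S$ be the tautological bundle on the Grassmannian and $L=\det(\mathcal S^\vee)$. In the frame $X,Y$ of $\mathcal S$, the section $f=\det(b|_{\mathcal S})$ of $L^{\otimes 2}$ is the Gram determinant. A plane on which $b$ is degenerate contains an isotropic vector, so the zero scheme of $f$ is $2$-anisotropic. If $h$ is the hyperplane class of $\pp^4$, then
$$
\deg\big(c_1(L)^{2^{m+1}-2}\cdot c_2(\mathcal S^\vee)^{r-2^m-1}\cdot h^4\cap[P]\big)
$$
is the Pl\"ucker degree of $\op{Gr}(2,2^m+1)$. This is the Catalan number $C_{2^m-1}$, which is odd. By Theorem \ref{repr}, $\dim\gamma-1\geq\dim S\geq 2^{m+1}-2$.
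\end{example}

\section{The main theorem}
\label{section-MT}

Let $\alpha_1,\ldots,\alpha_t$ be forms of degree $d$ and dimensions $r_1,\ldots,r_t$. Let $X^{(1)},\ldots,X^{(t)}$ be independent sets of variables of the respective sizes, and let $F=k(X^{(1)},\ldots,X^{(t)})$.

\begin{theorem}
\label{Main}
Let $\gamma$ be a form of degree $d$ and dimension $n$, and let $E/F$ be a finite extension. Suppose that $\alpha_1,\ldots,\alpha_t,\gamma$ are $N$-anisotropic and that
$$
\alpha_1(X^{(1)})\cdots\alpha_t(X^{(t)})=\gamma(Z_1,\ldots,Z_n)
$$
for some $Z_i\in E$. Let $e-1$ be the transcendence degree over $k$ of the field generated by the ratios of the non-zero $Z_i$. Then $e\leq n$, and
$$
[E:F]\cdot(x_1+\ldots+x_t)^e=0\quad\text{in}\quad(\zz/N)[x_1,\ldots,x_t]/(x_1^{r_1},\ldots,x_t^{r_t}).
$$
\end{theorem}

\begin{proof}
The inequality $e\leq n$ is clear. The $Z_i$ need not be homogeneous, so we use an extra factor to record the scalings. Put
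$$
P=\pp^{r_1-1}\times\ldots\times\pp^{r_t-1}\times\pp^t.
$$
We identify $k(P)$ with $F$ by taking the ratios $X^{(j)}_i/X^{(j)}_1$ as affine coordinates on $\pp^{r_j-1}$, and the elements $u_j=X^{(j)}_1$ as affine coordinates on $\pp^t$. Let $x_1,\ldots,x_t,h$ be the hyperplane classes of the factors. For $L=\co(1,\ldots,1,0)$ we have $c_1(L)=x_1+\ldots+x_t$.

The product of the forms $\alpha_j$ is a non-zero section $f$ of $L^{\otimes d}$. Its zero locus is the union of the preimages of the $Q_{\alpha_j}$, and so is $N$-anisotropic. Let $\sigma\in H^0(P,L)$ be the product of the first homogeneous coordinates of the factors $\pp^{r_j-1}$. Then
$$
\frac{f}{\sigma^d}=\frac{\alpha_1(X^{(1)})\cdots\alpha_t(X^{(t)})}{(u_1\cdots u_t)^d}.
$$
So the elements $z_i=Z_i\cdot\sigma/(u_1\cdots u_t)\in L_E$ satisfy $\gamma(z_1,\ldots,z_n)=f$. They have the same ratios as the $Z_i$. We are therefore in the situation of Theorem \ref{repr}, with $\dim S=e-1$.

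Let $x_1^{a_1}\cdots x_t^{a_t}$ be a monomial of degree $e$ with $a_j<r_j$ for all $j$. Its coefficient in $(x_1+\ldots+x_t)^e$ is
$$
\deg\Big(c_1(L)^e\cdot h^t\cdot\prod_{j=1}^t x_j^{r_j-1-a_j}\cap[P]\Big).
$$
By Theorem \ref{repr}, the product of this number and $[E:F]$ is divisible by $N$. All other monomials of degree $e$ vanish in the truncated polynomial ring.
\end{proof}

For $t=2$, $N=p$ and $E=F$ we obtain $n\geq e\geq r\circ_p s$. This proves part $(1)$ of Theorem \ref{Main-intro}, and with it Corollary \ref{quad}. The same bound holds if the $Z_i$ lie in an extension of $k(X,Y)$ of degree prime to $p$.

The case $t=1$ extends to all degrees the dimension bound contained in the Cassels--Pfister subform theorem.

\begin{corollary}
Let $\alpha$ and $\gamma$ be $p$-anisotropic forms of the same degree. If $\gamma$ represents $\alpha(X)$ over $k(X)$, then $\dim\gamma\geq\dim\alpha$.
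\end{corollary}

Over a {\it flexible} field in the sense of \cite{Iso}, that is, a field $k=k_0(t_1,t_2,\ldots)$ of rational functions in infinitely many variables, the bound can be stated in terms of values alone.

\begin{corollary}
Let $\alpha,\beta,\gamma$ be $p$-anisotropic forms of the same degree and of dimensions $r,s,n$ over a flexible field $k$. If the product of any value of $\alpha$ and any value of $\beta$ over $k$ is a value of $\gamma$ over $k$, then $n\geq r\circ_p s$.
\end{corollary}

\begin{proof}
Choose $r+s$ of the variables $t_i$ which do not occur in the coefficients of the forms, and call them $X$ and $Y$. Then $k=k'(X,Y)$, where the forms are defined over $k'$. They are $p$-anisotropic over $k'$, since $[K(X,Y):k]=[K:k']$ for every finite extension $K/k'$. The hypothesis, applied to the values $\alpha(X)$ and $\beta(Y)$, gives a rational composition over $k'$.
\end{proof}

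\section{Multiplicative forms}
\label{section-mult}

We start with the case where only two of the three forms coincide.

\begin{proposition}
\label{lagrange}
Let $\alpha$ and $\beta$ be $p$-anisotropic forms of the same degree and of dimensions $r$ and $s$. Suppose that $\beta$ represents $\alpha(X)\beta(Y)$ over $k(X,Y)$. Write $s=p^au$, where $u$ is prime to $p$. Then $r\leq p^a$.
\end{proposition}

\begin{proof}
By Theorem \ref{Main}, the polynomial $(x+y)^s=(x^{p^a}+y^{p^a})^u$ belongs to the ideal $(x^r,y^s)$ of $\ff_p[x,y]$. The monomial $x^{p^a}y^{s-p^a}$ occurs in it with the non-zero coefficient $u$, and is not divisible by $y^s$. So it is divisible by $x^r$.
\end{proof}

For quadratic forms in characteristic different from two, Proposition \ref{lagrange} also follows from Scully's theorem on the dimensions of forms which become hyperbolic over the function field of a quadric \cite{Scu}.

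\begin{proof}[Proof of Theorem \ref{Main-intro}$(2)$]
Let $\varphi$ be a $p$-anisotropic multiplicative form of dimension $n=p^au$, with $u$ prime to $p$. Proposition \ref{lagrange} for $\alpha=\beta=\varphi$ gives $n\leq p^a$. Hence $n=p^a$.

Let $a>0$. Theorem \ref{Main} for $N=\ind(\varphi)$ shows that $\ind(\varphi)$ divides $\binom ni$ for all $0<i<n$. Taking $i=1$, we see that the index is a power of $p$. Next,
$$
\binom{p^a}{p^{a-1}}=p\binom{p^a-1}{p^{a-1}-1},
$$
and the last binomial coefficient is congruent to $\pm1$ modulo $p$. So the index divides $p$. It is divisible by $p$ by assumption.
\end{proof}

\begin{example}
\label{generic-norm}
Let $n\geq 2$, and let $A/k$ be a separable field extension of degree $n$ whose normal closure has Galois group $\mathfrak S_n$. The norm $\varphi=N_{A/k}$ is an anisotropic multiplicative form of degree $n$ and dimension $n$. It has a non-trivial zero over $K$ if and only if $A\otimes_kK$ is not a field. This happens exactly when the fixed field of $\mathfrak S_i\times\mathfrak S_{n-i}$ embeds in $K$ for some $0<i<n$. Therefore
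$$
\ind(\varphi)=\gcd_{0<i<n}\binom ni.
$$
So the divisibility of binomial coefficients by the index, obtained above, cannot be improved in any dimension. The example also shows that $p$-anisotropy cannot be replaced by anisotropy in Theorem \ref{Main-intro}.
\end{example}

The form need not be multiplicative on the whole space. The same conclusion holds for a cone of degree prime to $p$.

\begin{proposition}
Let $V\subset\pp^{n-1}$ be a geometrically integral closed subvariety of degree prime to $p$, and let $C$ be the affine cone over it. Let $\varphi$ be a form in $n$ variables such that $V\cap Q_\varphi$ is $p$-anisotropic. Suppose that there is a rational map $\mu:C\times C\dashrightarrow C$ with $\varphi(\mu(v,v'))=\varphi(v)\varphi(v')$. Then $\dim C$ is a power of $p$.
\end{proposition}

\begin{proof}
Since $V$ has a zero-cycle of degree prime to $p$, it is not contained in $Q_\varphi$. Put $e=\dim C$ and $P=V\times V\times\pp^2$, so that $k(P)=k(C\times C)$. Let $x,y,h$ be the three hyperplane classes, and let $L=\co(1,1,0)$. Rescale the coordinates of $\mu$ as in the proof of Theorem \ref{Main}. We find that $\varphi$ represents the section $\varphi\boxtimes\varphi$ of $L^{\otimes\deg\varphi}$ over $k(P)$, with $S\subset V$. In particular, $\dim S<e$. By Theorem \ref{repr}, for $0<i<e$ the number
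$$
\deg\big((x+y)^e\cdot x^{e-1-i}y^{i-1}h^2\cap[P]\big)=\binom ei(\deg V)^2
$$
is divisible by $p$. So $(x+y)^e=x^e+y^e$ in $\ff_p[x,y]$, and $e$ is a power of $p$.
\end{proof}

\section{Sharpness of the bound}
\label{section-sharp}

For quadratic forms over $\rr$, the bound is attained by Pfister's identities \cite{Pf1}. In general we use the following theorem of Eliahou and Kervaire \cite{EK}, which for $p=2$ is due to Yuzvinsky \cite{Yuz}: if $r,s\leq p^m$, then the least cardinality of a sumset $I+J$, where $I,J\subset(\zz/p)^m$ have cardinalities $r$ and $s$, is $r\circ_p s$.

\begin{proof}[Proof of Theorem \ref{Main-intro}$(3)$]
Choose $m$ with $p^m\geq r,s$, and subsets $I,J$ as above with $|I+J|=r\circ_p s$. Let $k_0$ be any field. Put
$$
A=k_0(u_1,\ldots,u_m)\quad\text{and}\quad k=k_0(u_1^p,\ldots,u_m^p),
$$
where the $u_i$ are independent variables. The monomials in the $u_i$ give a grading of the $k$-algebra $A$ by $(\zz/p)^m$, with one-dimensional components. For a non-empty subset $H\subset(\zz/p)^m$, let $A_H$ be the sum of the components indexed by $H$. Let $\varphi_H$ be the restriction of the norm $N_{A/k}$ to $A_H$. This is a form of degree $p^m$ and dimension $|H|$.

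If $[K:k]$ is prime to $p$, then $A\otimes_kK$ is a field, because the two degrees are coprime. So every $\varphi_H$ is $p$-anisotropic. Since $A_I\cdot A_J\subset A_{I+J}$, we have the composition
$$
\varphi_I(v)\cdot\varphi_J(v')=\varphi_{I+J}(vv'),
$$
in which the forms have dimensions $r$, $s$ and $r\circ_p s$.
\end{proof}

\begin{remark}
If $\op{char}(k_0)=p$, the norm in this construction can be replaced by the form $v\mapsto v^p$. So in characteristic $p$ the bound is attained by forms of degree $p$, and every power of $p$ is the dimension of a $p$-anisotropic multiplicative form of degree $p$. In characteristic zero and for odd $p$, our examples of dimension $p^m$ have degree $p^m$. We do not know whether examples of degree $p$ exist there for large $m$.
\end{remark}

\end{document}
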